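\documentclass[11pt,a4paper]{article}

\usepackage[left=18mm,right=18mm,top=20mm,bottom=22mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\setlist{leftmargin=*,itemsep=2pt,topsep=4pt}
\numberwithin{equation}{section}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{Closed submanifolds of negative Ricci curvature\\
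  in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider closed embedded submanifolds of dimension $n\ge2$ whose induced
metric has negative Ricci curvature. We prove that they exist in $\R^{n+2}$
for every $n$, which determines their least possible codimension in Euclidean
space. We then show that every closed submanifold of dimension and codimension
at least two, in any Riemannian manifold, can be approximated after adding
small handles by submanifolds of arbitrarily negative Ricci curvature.
In particular, such submanifolds represent all codimension-two homology classes
of a closed oriented manifold of dimension at least four. In each case the mean
curvature can be made arbitrarily small compared with the least singular value
of the second fundamental form.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:introduction}

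Negative Ricci curvature places no restriction on the topology of a manifold
of dimension at least three. This was proved by Gao--Yau~\cite{GaoYau} in
dimension three and by Lohkamp~\cite{Lohkamp} in general. By Nash's
theorem~\cite{Nash}, the resulting metrics are induced by Euclidean embeddings
of large codimension. In small codimension, however, the Gauss equation turns
the same condition into a strong constraint on the shape of the embedding.

Hypersurfaces have received most of the attention. No closed Euclidean
hypersurface has negative Ricci curvature. Efimov~\cite{Efimov} proves that a
complete surface in $\R^3$ cannot have Gauss curvature bounded above by a
negative constant. Reilly and Yau conjectured the same statement for the Ricci
curvature of complete hypersurfaces in $\R^{n+1}$. Smyth--Xavier~\cite{SX}
prove it for $n=3$, and for larger $n$ under an additional hypothesis on the
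sectional curvature. For surfaces, one more normal direction removes both
obstructions: Rozendorn~\cite{Rozendorn} constructs a closed surface of negative
curvature in $\R^4$.

This leaves the problem of finding, for each $n\ge3$, the least codimension of a
closed $n$-dimensional Euclidean submanifold with negative Ricci curvature.
Products of Rozendorn's surface give codimension $n$ when $n$ is even.
To our knowledge, no example of codimension two was known for any $n\ge3$.
We solve this problem in all dimensions, and we obtain an existence theorem in
every ambient manifold.

Let $M^n$ be a submanifold of a Riemannian manifold $(X^{n+q},h)$, with second
fundamental form $\II$ and mean curvature vector $H\coloneqq\tr\II$.
Given $0<\theta<1$, we call $M$ \emph{$\theta$-minimal} if
\begin{equation}\label{eq:theta-minimal}
  |H|<\theta\,|\II(v,\cdot)|
  \qquad\text{for every unit vector }v\in TM.
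\end{equation}
This condition is unchanged when $h$ is multiplied by a positive constant.
In Euclidean space it implies that the Ricci curvature is negative
(Lemma~\ref{lem:gauss}). We write $\#_k(S^1\times S^{n-1})$ for the connected
sum of $k$ copies of $S^1\times S^{n-1}$.

\begin{mainthm}[Closed submanifolds of Euclidean space]\label{thm:A}
For every $n\ge2$ and $0<\theta<1$, there are an integer $k$ and a smooth
$\theta$-minimal embedding of $\#_k(S^1\times S^{n-1})$ into $\R^{n+2}$.
Consequently, the least codimension of a closed $n$-dimensional Euclidean
submanifold with negative Ricci curvature is two.
\end{mainthm}

In the remaining theorems the ambient metric is arbitrary, and the position of
the submanifold is prescribed.

\begin{mainthm}[Approximation after adding handles]\label{thm:B}
Let $N^n$ be a closed connected submanifold of $(X^{n+q},h)$, where $n\ge2$ and
$q\ge2$. Let $0<\theta<1$ and $\Lambda,\delta>0$. Then there are an integer $k$,
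a submanifold $M\subset X$ diffeomorphic to the connected sum of $N$ and
$\#_k(S^1\times S^{n-1})$, and a continuous map $\pi:M\to N$ such that:
\begin{enumerate}[label=(\roman*)]
\item $M$ is $\theta$-minimal and $\Ric_M\le-\Lambda$;
\item $\pi$ is a homeomorphism over the complement of a finite subset of $N$,
and $\dist_h(x,\pi(x))<\delta$ for all $x\in M$.
\end{enumerate}
\end{mainthm}

\begin{mainthm}[Representatives of homology classes]\label{thm:C}
Let $(X^{n+q},h)$ be closed, connected and oriented, where $n\ge2$ and $q\ge2$.
Let $0<\theta<1$ and $\Lambda>0$. If $q=2$, every class in $H_n(X;\Z)$ is
represented by a closed connected oriented $\theta$-minimal submanifold with
$\Ric\le-\Lambda$. If $q>2$, the same holds for a nonzero multiple of every class.
\end{mainthm}

\begin{remark}[Codimension one]\label{rem:hypersurfaces}
At a point of a closed immersed hypersurface of $\R^{n+1}$ farthest from the
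origin, the second fundamental form is definite, so the Ricci curvature is
positive. Hence the codimension in Theorems~\ref{thm:A} and~\ref{thm:B} cannot
be lowered.
\end{remark}

\begin{remark}[The handles]\label{rem:handles}
For $n=2$, the Gauss--Bonnet theorem shows that the handles in
Theorem~\ref{thm:B} are necessary. For $n\ge3$, we do not know whether one can
take $k=0$. Thus we do not prove that every closed submanifold is isotopic to one
of negative Ricci curvature, and we do not recover the theorems of Gao--Yau and
Lohkamp.
\end{remark}

\begin{example}\label{ex:efimov}
Rescale a submanifold from Theorem~\ref{thm:A} and pass to its universal cover.
The result is a complete simply connected $n$-manifold with $-C\le\Ric\le-1$,
isometrically immersed in a bounded subset of $\R^{n+2}$ with bounded second
fundamental form. So the codimension-two analogue of the Reilly--Yau conjecture
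fails in every dimension. The conjecture itself, which concerns hypersurfaces,
is not addressed here.
\end{example}

The closest earlier result in higher dimensions is due to
Mohsen~\cite[Theorem~1(b)]{Mohsen}. He constructs complete intersections of
negative Ricci curvature in any projective manifold, in complex codimension at
least two; see also Ancona--Gayet~\cite{AG}. He observes that a complex
hypersurface of a flat abelian variety never has negative Ricci curvature.
For complex submanifolds, then, real codimension four is in general necessary.
Theorems~\ref{thm:B} and~\ref{thm:C} reach real codimension two and need no
complex structure, at the price of replacing minimality
by~\eqref{eq:theta-minimal}.

For surfaces, Caniato~\cite{Caniato} constructs closed embedded minimal surfaces
of negative curvature in the round $S^4$. He also records a question of Song,
asking whether every closed Riemannian manifold of dimension at least four
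contains a closed immersed minimal surface of negative curvature.
The case $n=2$ of Theorem~\ref{thm:B} gives $\theta$-minimal surfaces of negative
curvature for every $\theta>0$. It does not answer Song's question, since our
construction also works in Euclidean space, which has no closed minimal
submanifolds.

The proofs run as follows. To leading order, the second fundamental form of a
small graph is the Hessian of the graphing function. We therefore rescale $N$ and
look for an almost harmonic normal field, with poles at a net of points, whose
Hessian has no kernel. A kernel vector must satisfy $nq$ equations, while the
unit tangent bundle has dimension $2n-1$. So kernels can be avoided once $q\ge2$,
and the main task is to avoid them with a bound independent of the rescaling.
Obtaining such bounds from local perturbations along a net is an idea of
Donaldson~\cite{Donaldson}, which Mohsen~\cite{Mohsen} applies to second
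fundamental forms. Our perturbations are truncated multipoles, and we choose
their coefficients by the Lov\'asz local lemma.

For Theorem~\ref{thm:A}, we replace each pole by half of a catenoid, stack
reflected copies of the resulting sheet, and bend the stack into a ring.
Joining nearby sheets by catenoids is a familiar device for minimal surfaces; see
Kapouleas--Yang~\cite{KY}, Traizet~\cite{Traizet} and Caniato~\cite{Caniato}.
Because~\eqref{eq:theta-minimal} is an open condition, we have no equation to
solve and no forces to balance. For Theorem~\ref{thm:B}, we close each
half-catenoid with a small copy of a submanifold from Theorem~\ref{thm:A}, opened
at a point of its convex hull. The use of many small copies of one model follows
the scheme of Lohkamp's intrinsic construction~\cite{Lohkamp}.

\subsection*{Organization}
Conventions and the quoted results are collected in Section~\ref{sec:notation}.
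Section~\ref{sec:estimates} contains elementary estimates for graphs and
catenoids. In Section~\ref{sec:hessian} we construct the almost harmonic normal
field and the associated sheet. Theorems~\ref{thm:A}, \ref{thm:B}
and~\ref{thm:C} are proved in Sections~\ref{sec:euclidean},
\ref{sec:approximation} and~\ref{sec:homology}, respectively.

\section{Notation and background results}\label{sec:notation}

\subsection{Conventions}
Manifolds and metrics are smooth, and submanifolds are embedded unless we say
otherwise. Throughout, $n\ge2$ and $q\ge2$. Norms of tensors are
Hilbert--Schmidt norms. Coordinate derivatives are written $D$ and covariant
derivatives $\nabla$. We write $e_1$ for the first standard basis vector of
$\R^q$ and $r\coloneqq|x|$ for $x\in\R^n$. A function of $r$ is also regarded as
a radial function of $x$.

Fix a smooth function $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,\frac12]$ and
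$\chi=0$ on $[1,\infty)$. Given $s,\beta>0$, there is a smooth radial function
$\phi:\R^n\to[0,1]$ such that
\begin{equation}\label{eq:log-cutoff}
  \phi=0\text{ near }0,\qquad \phi=1\text{ for }r\ge s,\qquad
  r|D\phi|+r^2|D^2\phi|\le\beta.
\end{equation}
Indeed, take $\phi\coloneqq\chi(T^{-1}\log(s/r))$ with $T$ large. We call $\phi$
a \emph{logarithmic cutoff}.

Let $\Gamma\coloneqq r^{2-n}/(n-2)$ if $n\ge3$, and $\Gamma\coloneqq-\log r$ if
$n=2$. This function is harmonic on $\R^n\setminus\{0\}$ and positive for $r<1$,
and
\begin{equation}\label{eq:hessian-gamma}
  D^2\Gamma(v,w)=
  \frac{n\langle x,v\rangle\langle x,w\rangle-r^2\langle v,w\rangle}{r^{n+2}}.
\end{equation}
The eigenvalues of $D^2\Gamma$ are $(n-1)r^{-n}$ and $-r^{-n}$.

\subsection{Bilinear forms and curvature}
Let $B:\R^n\times\R^n\to\R^q$ be symmetric and bilinear. We set
\[
  \mu(B)\coloneqq\min_{|v|=1}|B(v,\cdot)|.
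\]
Then $|\mu(B)-\mu(B')|\le|B-B'|$ and $|\tr B|\le\sqrt n\,|B|$. Moreover,
$\mu(B)\ge\mu(\langle B,e\rangle)$ for every unit vector $e\in\R^q$, where $\mu$
is defined in the same way for scalar forms.

\begin{definition}\label{def:theta}
The form $B$ is \emph{$\theta$-minimal} if $|\tr B|<\theta\mu(B)$.
\end{definition}

Thus a submanifold is $\theta$-minimal exactly when its second fundamental form
is $\theta$-minimal at each point. The inequality $\Ric\le-\Lambda$ means that
$\Ric(v,v)\le-\Lambda$ for all unit tangent vectors $v$.

\subsection{Rescaled charts}\label{sec:charts}
Let $(N^n,g)$ be closed, and let $E\to N$ be a Euclidean vector bundle of rank
$q$ with a metric connection. For large $R$, we give $N$ the metric $R^2g$ and
leave $E$ unchanged. The symbol $o(1)$ denotes a quantity that tends to zero as
$R\to\infty$, uniformly on $N$, when all other parameters are fixed.

The \emph{chart at $y\in N$} consists of normal coordinates at $y$, together with
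the trivialization of $E$ obtained by radial parallel transport of an orthonormal
basis of $E_y$. If $E=N\times\R^q$ has the trivial connection, we use the standard
basis. On any coordinate ball of fixed radius, the metric converges smoothly to
the Euclidean metric and the connection forms converge smoothly to zero as
$R\to\infty$, uniformly in $y$. A \emph{standard chart centred at $p$} is the
chart at a point within distance $1$ of $p$, translated so that $p$ has
coordinate $0$. Once such a chart is chosen, $B_p(s)$ denotes the coordinate ball
$\{r<s\}$.

Suppose that $N\subset(X,h)$ and that $E$ is the normal bundle. Replacing $h$ by
$R^2h$ does not change the isomorphism class of $E$ as a Euclidean bundle with
connection, so the preceding conventions apply. For large $R$, the normal
exponential map embeds the disc bundle of radius $2$. Composing it with a
standard chart gives coordinates on $X$ with values in $\R^n\times\R^q$, which we
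call a \emph{Fermi chart}. On bounded sets in a Fermi chart, $R^2h$ differs from
the Euclidean metric by $o(1)$ in $C^1$.

\subsection{Quoted results}
We use the symmetric form of the local lemma of Erd\H{o}s and
Lov\'asz~\cite[Corollary~5.1.2]{AS}.

\begin{theorem}\label{thm:local-lemma}
Consider finitely many events, each of probability at most $p_0$. Suppose that
each is independent of the family of all but at most $d$ of the others.
If $3p_0(d+1)\le1$, then with positive probability none of them occurs.
\end{theorem}

The next result, due to Thom~\cite[Chapitre~II]{Thom}, is needed only for
Theorem~\ref{thm:C}.

\begin{theorem}\label{thm:thom}
Every integral homology class of a closed oriented manifold has a nonzero multiple
represented by a closed oriented submanifold. A class of codimension two is itself
so represented.
\end{theorem}

\section{Curvature and catenoid estimates}\label{sec:estimates}

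We begin with the reason for Definition~\ref{def:theta}.

\begin{lemma}\label{lem:gauss}
Let $M^n\subset(X,h)$ be $\theta$-minimal, and suppose that the sectional
curvature of $h$ is at most $\kappa$ along $M$. Then
\[
  \Ric_M\le(n-1)\kappa-(1-\theta)\mu(\II)^2.
\]
\end{lemma}
\begin{proof}
For a unit vector $v$, the contracted Gauss equation gives
\[
  \Ric_M(v,v)\le(n-1)\kappa+\langle H,\II(v,v)\rangle-|\II(v,\cdot)|^2.
\]
By~\eqref{eq:theta-minimal}, the middle term is at most
$\theta|\II(v,\cdot)|^2$.
\end{proof}

The next lemma lets us work with Hessians in Euclidean coordinates.

\begin{lemma}\label{lem:perturb}
The following statements hold for $n$-dimensional submanifolds of $\R^{n+q}$.
\begin{enumerate}[label=(\roman*)]
\item For the graph of a map $u$ with $|Du|\le1$, there are orthonormal tangent
and normal frames in which
\[
  |\II-D^2u|\le C(n,q)\,|Du|\,|D^2u|.
\]
\item Given $c>0$ and $0<\theta<\frac12$, there is $\sigma>0$ with the following
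property. Suppose that at some point the Euclidean second fundamental form is
$\theta$-minimal and satisfies $\mu(\II)\ge c$ and $|\II|\le c^{-1}$. Let $h$ be a
metric with $|h-h_{\mathrm{Eucl}}|+|Dh|\le\sigma$ at that point. Then the second
fundamental form $\II^h$ is $2\theta$-minimal there, and $\mu(\II^h)\ge c/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $G(x)\coloneqq(x,u(x))$ we have
$\II(\partial_iG,\partial_jG)=(0,\partial_i\partial_ju)^\perp$. The tangent and
normal spaces have orthonormal frames within $C|Du|$ of the coordinate frames.
This gives~(i).

In~(ii), $\II^h$ is obtained from $\II$ by adding the Christoffel symbols of $h$
and projecting onto the $h$-normal space. In suitable orthonormal frames,
therefore, $|\II^h-\II|\le C\sigma(1+c^{-1})$. The conclusion follows for small
$\sigma$.
\end{proof}

We next describe the necks. For $0<a<1$, we always write
$\eps\coloneqq a^{n-1}$, and we define
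\[
  c_a(r)\coloneqq\eps\Gamma(r)+\int_r^\infty
  \Bigl(\frac{\eps}{\sqrt{s^{2n-2}-\eps^2}}-\frac{\eps}{s^{n-1}}\Bigr)ds
  \quad(r\ge a),\qquad \ell_a\coloneqq c_a(a).
\]

\begin{lemma}\label{lem:catenoid}
The graphs $z=c_a(r)$ and $z=2\ell_a-c_a(r)$ join along the \emph{waist}
$\{r=a,\ z=\ell_a\}$ to form a smooth minimal hypersurface of $\R^n\times\R$ with
$\mu(\II)=\eps r^{-n}$. We have $0<c_a(r)<\ell_a$ for $a<r<1$, and
\begin{equation}\label{eq:catenoid}
  |D^j(c_a-\eps\Gamma)|\le C(n)\Bigl(\frac ar\Bigr)^{2n-2}\eps\,r^{2-n-j}
  \qquad(r\ge2a,\ 0\le j\le2).
\end{equation}
As $a\to0$, we have $\ell_a\to0$ and $\ell_a/\eps\to\infty$.
\end{lemma}
\begin{proof}
Since $c_a'=-\eps(r^{2n-2}-\eps^2)^{-1/2}$, the two graphs are the halves of the
$n$-dimensional catenoid of waist radius $a$. Its principal curvatures are, up to
a common sign, $\eps r^{-n}$ with multiplicity $n-1$ and $-(n-1)\eps r^{-n}$.
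The function $c_a$ is decreasing and exceeds $\eps\Gamma$. Expanding the integrand
in powers of $(a/s)^{2n-2}$ gives~\eqref{eq:catenoid}. Finally, the substitution
$s=at$ shows that $\ell_a=\eps\Gamma(a)+T_na$ for a constant $T_n>0$.
\end{proof}

Our perturbations will be built from derivatives of $\Gamma$ of order $n+1$.
They decay quickly, and the following lemma shows that there are enough of them.

\begin{lemma}\label{lem:span}
For all nonzero $x,v\in\R^n$, the covectors
$D^2(\partial^\alpha\Gamma)(x)(v,\cdot)$ with $|\alpha|=n+1$ span $(\R^n)^*$.
\end{lemma}
\begin{proof}
Suppose that they all vanish on some $w\ne0$, and set
$f\coloneqq\partial_v\partial_w\Gamma$. Then all derivatives of $f$ of order $n+1$
vanish at $x$. Each $\partial^\gamma f$ is homogeneous of degree $-n-|\gamma|\ne0$,
so Euler's identity shows that all derivatives of lower order vanish at $x$ as
well. By~\eqref{eq:hessian-gamma}, $r^{n+2}f$ is the quadratic polynomial
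\[
  Q(y)=n\langle y,v\rangle\langle y,w\rangle-|y|^2\langle v,w\rangle.
\]
Its two-jet at $x$ vanishes, so $Q\equiv0$. Taking $0\ne y\perp v$ gives
$\langle v,w\rangle=0$. Then $Q(v+w)=n|v|^2|w|^2\ne0$, a contradiction.
\end{proof}

\section{Almost harmonic sections with nondegenerate Hessian}\label{sec:hessian}

The following proposition is the main step. Its constants do not depend on $R$,
although the number of poles grows like $R^n$.

\begin{proposition}\label{prop:section}
Let $0<\theta<1$. There are $0<r_1<\frac1{50}$ and $C_1>0$, depending only on
$n,q,\theta$, with the following property. For every $(N,g,E)$ as in
Section~\ref{sec:charts} and all sufficiently large $R$, there are a nonempty
finite set $P\subset N$ with mutual distances at least $\frac12$, a standard chart
centred at each $p\in P$, and a smooth section $U$ of $E$ over $N\setminus P$ such
that:
\begin{enumerate}[label=(\roman*)]
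\item On $B_p(3r_1)\setminus\{p\}$ we have $U=\pm\Gamma e_1$. Each sign occurs for
half of the points of $P$.
\item Outside the balls $B_p(r_1)$, the form $\nabla^2U$ is $\theta$-minimal, and
\[
  |U|+|\nabla U|+|\nabla^2U|\le C_1,\qquad \mu(\nabla^2U)\ge C_1^{-1}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We use a parameter $L\ge4$, which is fixed in Step~3, and we always take $R$ large
in terms of $L$. Constants denoted by $C$ depend only on $n,q,\theta$. In
particular, they do not depend on $L$.

\medskip
\noindent\emph{Step 1. The poles.}
Let $Y\subset N$ be a maximal set of points with mutual distances at least $1$.
The closed unit balls about $Y$ cover $N$. For large $R$, a ball of radius
$t\le3L^{n+1}$ contains at most $C(1+t)^n$ points of $Y$. Hence
\begin{equation}\label{eq:sum}
  \sum_{\substack{y\in Y\\ \dist(y,z)\le L^{n+1}}}
  (1+\dist(y,z))^{-n-1}\le C\qquad(z\in N).
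\end{equation}
The constants in these two bounds depend only on $n$.

In the chart at $y\in Y$, consider the two points
$x_\pm\coloneqq\pm(\frac14,0,\ldots,0)$. Let $P$ be the set of all these points.
Their mutual distances are at least $\frac12$, and translating the chart at $y$
gives a standard chart centred at each. We write
$N_s\coloneqq N\setminus\bigcup_{p\in P}B_p(s)$. Define
\[
  V\coloneqq\sum_{y\in Y}V_y,\qquad
  V_y(x)\coloneqq\chi\Bigl(\frac{|x|}{L^{n+1}}\Bigr)
  \bigl(\Gamma(x-x_+)-\Gamma(x-x_-)\bigr)e_1,
\]
where $V_y$ is written in the chart at $y$ and extended by zero.
The leading terms of the two poles cancel, so
\begin{equation}\label{eq:dipole}
  |D^jV_y(x)|\le C|x|^{1-n-j}\qquad(|x|\ge1,\ 0\le j\le3).
\end{equation}
The number of terms that are nonzero at a given point is bounded independently of
$R$. So, at a fixed distance from the poles, replacing coordinate derivatives by
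covariant derivatives in these sums causes an error $o(1)$.

By~\eqref{eq:sum} and~\eqref{eq:dipole}, there is $C_0=C_0(n)$ such that
\begin{equation}\label{eq:regular-part}
  |\nabla^2(V\mp\Gamma e_1)|\le C_0\quad\text{on }B_p(\tfrac1{10})
\end{equation}
for each $p\in P$, with the sign determined by the pole. Fix
$0<r_0\le\frac1{20}$ with
\begin{equation}\label{eq:r0}
  (C_0+3)r_0^n\le\frac{\theta}{4\sqrt n}.
\end{equation}
The same two estimates give $|\nabla^2V|+|\nabla^3V|\le C$ on $N_{r_0/2}$.

Away from its poles, $V_y$ is harmonic in its coordinates except where
$\frac12L^{n+1}\le|x|\le L^{n+1}$. There its Laplacian is at most
$C(L^{n+1})^{-n-1}$. At most $C(L^{n+1})^n$ terms contribute at a point, so
\begin{equation}\label{eq:trace-V}
  |\tr\nabla^2V|\le CL^{-n-1}+o(1)\quad\text{on }N_{r_0}.
\end{equation}

\medskip
\noindent\emph{Step 2. A family of perturbations.}
For $|\alpha|=n+1$, set
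$\psi_\alpha\coloneqq(1-\chi(r/r_0))\,\partial^\alpha\Gamma$. This function is
smooth on $\R^n$, equals $\partial^\alpha\Gamma$ for $r\ge r_0$, and satisfies
\[
  |D^j\psi_\alpha|\le C(1+r)^{1-2n-j}\qquad(0\le j\le3).
\]
For each $y\in Y$, let $\xi_y=(\xi_{y,\alpha})_{|\alpha|=n+1}$ be a family of
vectors in $\R^q$ with $|\xi_y|\le1$. Define
\[
  W\coloneqq\sum_{y\in Y}W_y,\qquad
  W_y(x)\coloneqq\lambda\,\chi\Bigl(\frac{|x|}{L}\Bigr)
  \sum_{|\alpha|=n+1}\psi_\alpha(x-x_+)\,\xi_{y,\alpha}.
\]
Since $1-2n\le-n-1$, the bound~\eqref{eq:sum} allows us to fix
$\lambda=\lambda(n,q,\theta)>0$ so that $|\nabla^jW|\le1$ on $N$ for $0\le j\le3$,
whatever the coefficients. On $N_{r_0}$, the coordinate Laplacian of $W_y$
vanishes unless $\frac L2\le|x|\le L$, where it is at most $CL^{-2n-1}$.
At most $CL^n$ terms contribute at a point. Writing $A\coloneqq\nabla^2(V+W)$ and
using~\eqref{eq:trace-V}, we obtain
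\begin{equation}\label{eq:A-bounds}
  |\tr A|\le CL^{-n-1}+o(1)\quad\text{on }N_{r_0},\qquad
  |A|+|\nabla A|\le C\quad\text{on }N_{r_0/2}.
\end{equation}

\medskip
\noindent\emph{Step 3. The choice of coefficients.}
Choose the $\xi_y$ independently, each uniformly distributed in its unit ball.
For $y\in Y$, let $S_y$ be the set of pairs $(z,v)$ such that $z\in N_{r_0}$,
$\dist(z,y)\le1$, and $v\in T_zN$ is a unit vector. For $0<\eta<r_0/4$, let
$\mathcal E_y$ be the event that
\[
  |A_z(v,\cdot)|\le\eta\quad\text{for some }(z,v)\in S_y.
\]

Fix $(z,v)\in S_y$ and all the coefficients except $\xi_y$. Then
$\xi_y\mapsto A_z(v,\cdot)$ is an affine map into $T_z^*N\otimes E_z$, a space of
dimension $nq$. In the chart at $y$, its linear part is, up to $o(1)$,
\[
  \xi_y\longmapsto\lambda\sum_{|\alpha|=n+1}
  D^2(\partial^\alpha\Gamma)(x-x_+)(v,\cdot)\otimes\xi_{y,\alpha},
  \qquad r_0\le|x-x_+|\le\tfrac54.
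\]
This map is surjective by Lemma~\ref{lem:span}. By compactness in $(x,v)$, it has
a right inverse of norm at most $C$. Hence, for every $s>0$,
\begin{equation}\label{eq:small-ball}
  \mathbb P\bigl(|A_z(v,\cdot)|\le s\bigr)\le Cs^{nq}.
\end{equation}
The set $S_y$ contains an $\eta$-dense subset with at most $C\eta^{1-2n}$
elements, chosen independently of the coefficients. If $\mathcal E_y$ occurs, the
second bound in~\eqref{eq:A-bounds} gives $|A_z(v,\cdot)|\le C\eta$ at one of
these elements. Since $q\ge2$, it follows from~\eqref{eq:small-ball} that
\[
  \mathbb P(\mathcal E_y)\le C\eta^{nq-2n+1}\le C\eta.
\]

The event $\mathcal E_y$ is determined by the $\xi_{y'}$ with
$\dist(y,y')\le L+1$. It is therefore independent of the family of events
$\mathcal E_{y'}$ with $\dist(y,y')>2L+2$, and this family omits at most $CL^n$
events. So Theorem~\ref{thm:local-lemma} applies with
\[
  \eta\coloneqq c_0L^{-n}
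\]
for a small constant $c_0=c_0(n,q,\theta)>0$. We obtain coefficients for which
$\mu(A)>\eta$ on all of $N_{r_0}$.

The trace in~\eqref{eq:A-bounds} is of smaller order in $L$ than $\eta$.
We now fix $L=L(n,q,\theta)$ so large that, for all large $R$,
\begin{equation}\label{eq:outside}
  |\tr A|\le\theta\eta<\theta\mu(A)\quad\text{on }N_{r_0}.
\end{equation}

\medskip
\noindent\emph{Step 4. The form near the poles.}
On $B_p(r_0)$, write $V+W=\pm\Gamma e_1+Z$. By~\eqref{eq:regular-part}, we have
$|D^2Z|\le C_0+2$ for large $R$. Since $L$ is now fixed, $|Z|+|DZ|$ is bounded in
terms of $n,q,\theta$. Let $\phi$ be a logarithmic cutoff~\eqref{eq:log-cutoff}
with $s=r_0$. If $\beta=\beta(n,q,\theta)$ is small, then for $0<r\le r_0$,
\[
  |D^2(\phi Z)|\le C_0+2+\Bigl(\frac{r_0}r\Bigr)^2
  \le(C_0+3)\Bigl(\frac{r_0}r\Bigr)^n
  \le\frac{\theta}{4\sqrt n}\,r^{-n},
\]
where the last step is~\eqref{eq:r0}. Set $U\coloneqq\pm\Gamma e_1+\phi Z$ on each
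$B_p(r_0)\setminus\{p\}$, and $U\coloneqq V+W$ on $N_{r_0}$. On the punctured
balls, \eqref{eq:hessian-gamma} gives
\begin{equation}\label{eq:inside}
  \mu(D^2U)\ge\tfrac34r^{-n},\qquad |\tr D^2U|\le\tfrac\theta4r^{-n}.
\end{equation}
Choose $0<r_1<r_0/3$ such that $\phi=0$ for $r\le3r_1$. Then~(i) holds.
On $N_{r_1}$, the section $U$ is bounded in $C^2$ in terms of $n,q,\theta$.
In particular, $\nabla^2U=D^2U+o(1)$ on the annuli $r_1\le r\le r_0$.
Now~(ii) follows from~\eqref{eq:outside} and~\eqref{eq:inside}.
\end{proof}

We turn this section into a submanifold with boundary. Let $N\subset X$ be closed,
give $X$ the metric $R^2h$, and apply Proposition~\ref{prop:section} to the normal
bundle. For $0<a<r_1/2$, define a section $U_a$ over
$N\setminus\bigcup_pB_p(a)$ by
\[
  U_a\coloneqq
  \begin{cases}
    \pm\bigl(\eps\Gamma+\chi(\frac r{3r_1})(c_a-\eps\Gamma)\bigr)e_1
      &\text{on }B_p(3r_1)\setminus B_p(a),\\
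    \eps U&\text{elsewhere},
  \end{cases}
\]
with the signs from Proposition~\ref{prop:section}(i). The \emph{sheet}
$\Sigma_a$ is the image of $U_a$ under the normal exponential map. In the Fermi
chart at $p$, the part of $\Sigma_a$ with $r\le r_1$ is the half-catenoid
$\{(x,\pm c_a(r)e_1)\}$. The boundary of $\Sigma_a$ consists of the waists.

\begin{lemma}\label{lem:sheet}
Let $0<\theta<\frac14$. For every sufficiently small $a$, there is $c>0$ such that
the following statements hold for all sufficiently large $R$.
\begin{enumerate}[label=(\roman*)]
\item $|U_a|\le\ell_a<1$, and $|U_a|=\ell_a$ only on the boundary.
\item Every point of $\Sigma_a$ lies in the region $r\le1$ of a Fermi chart in
which the Euclidean second fundamental form at that point is $2\theta$-minimal and
satisfies $\mu(\II)\ge c$ and $|\II|\le c^{-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Over the balls $B_p(r_1)$, both statements follow from Lemma~\ref{lem:catenoid}.
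Outside these balls, \eqref{eq:catenoid} gives $U_a=\eps U+O(\eps^3)$ in $C^2$,
with a constant independent of $R$. Hence $|U_a|\le2C_1\eps<\ell_a$ there for
small $a$. In a Fermi chart centred at the foot of the given point,
Lemma~\ref{lem:perturb}(i) gives
\[
  \eps^{-1}\II=\nabla^2U+O(\eps)+o(1).
\]
Proposition~\ref{prop:section}(ii) now proves~(ii), once $a$ is small and $R$ is
large.
\end{proof}

\section{Closed submanifolds of Euclidean space}\label{sec:euclidean}

When the ambient manifold is a product $N\times\R^2$, all waists of the sheet lie
in two parallel hypersurfaces. This allows us to extend the sheet by reflection.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
It suffices to construct a $4\theta$-minimal embedding for each
$0<\theta<\frac14$. Take $X=S^n\times\R^2$ with the product metric and
$N=S^n\times\{0\}$. After rescaling, $X$ is the product of a sphere of radius $R$
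and a Euclidean plane with coordinates $(z,t)$, where $e_1=\partial_z$.
Fix $a$ and $c$ as in Lemma~\ref{lem:sheet}.

The sheet $\Sigma_a$ lies in $\{|z|\le\ell_a,\ |t|<1\}$. It meets each of the
hypersurfaces $z=\pm\ell_a$ in exactly half of its waists, and nowhere else.
Reflect $\Sigma_a$ successively in the hypersurfaces $z=(2j+1)\ell_a$, $j\in\Z$.
By Lemma~\ref{lem:catenoid}, adjacent copies form a full catenoid near each common
waist. Their union $\widetilde\Sigma$ is therefore a smooth submanifold without
boundary, invariant under $z\mapsto z+4\ell_a$. The reflections are Euclidean
isometries in the Fermi charts, so the bounds of Lemma~\ref{lem:sheet}(ii) hold on
all of $\widetilde\Sigma$.

For a positive integer $m$, set $\rho\coloneqq2m\ell_a/\pi$, and define
\[
  F(\omega,z,t)\coloneqq
  \Bigl(\bigl(R+(\rho+t)\cos\tfrac z\rho\bigr)\omega,\
  (\rho+t)\sin\tfrac z\rho\Bigr)\in\R^{n+1}\times\R,
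\]
where $\omega$ belongs to the unit sphere $S^n\subset\R^{n+1}$.
If $R>\rho+1>2$, then $F$ induces an embedding of
$S^n\times(\R/4m\ell_a\Z)\times(-1,1)$ into $\R^{n+2}$. Thus
$K\coloneqq F(\widetilde\Sigma)$ is a closed submanifold. The pullback of the
Euclidean metric by $F$ is
\[
  \Bigl(1+\frac{\rho+t}R\cos\frac z\rho\Bigr)^2R^2g_{S^n}
  +\Bigl(1+\frac t\rho\Bigr)^2dz^2+dt^2.
\]
On the region $r\le1$, $|t|<1$ of each Fermi chart, and for all $z$, this metric
differs from the Euclidean one by $O(\rho^{-1})+o(1)$ in $C^1$. The constant $c$
depends on neither $m$ nor $R$. So we may choose first $m$ and then $R$ so large
that Lemma~\ref{lem:perturb}(ii) applies at every point. It shows that $K$ is
$4\theta$-minimal.

It remains to identify $K$. It consists of $2m$ copies of $S^n$, each with $\#P$
disjoint coordinate balls removed, glued by the identity along $m\,\#P$ pairs of
boundary spheres. Both signs occur in $P$, so $K$ is connected. Orienting
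consecutive copies oppositely gives an orientation of $K$. Hence $2m-1$ of the
gluings form the connected sum of the spheres, and each of the others adds an
orientable handle. Therefore $K$ is diffeomorphic to $\#_k(S^1\times S^{n-1})$
with $k=m\,\#P-2m+1$.

The last assertion of the theorem follows from Lemma~\ref{lem:gauss} and
Remark~\ref{rem:hypersurfaces}.
\end{proof}

\section{Approximation after adding handles}\label{sec:approximation}

We first prepare a cap for a single waist. At a lowest point of a closed
$\theta$-minimal submanifold, the vertical part of the second fundamental form is
semidefinite, so it is controlled by the mean curvature. The other normal
direction must then account for $\mu(\II)$. This leaves the vertical direction
free for a neck. We write points of $\R^{n+2}$ as $(x,z,t)$ with $x\in\R^n$.

\begin{lemma}\label{lem:cap}
Let $0<\theta<\frac14$ and $0<r_1<1$, and let $K^n\subset\R^{n+2}$ be closed,
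connected and $\theta$-minimal. For every sufficiently small $a$, there is a
compact $4\theta$-minimal submanifold
\[
  K_a\subset\{r\le r_1,\ \ell_a\le z\le1,\ |t|\le1\},
\]
diffeomorphic to $K$ with an open coordinate ball removed. It meets $\{z=\ell_a\}$
exactly in its boundary, and near the boundary it coincides with the half-catenoid
$\{z=2\ell_a-c_a(r),\ t=0\}$.
\end{lemma}

\begin{proof}
Rescale $K$ to have diameter less than $r_1/2$, and choose a point at which a
nonzero linear function attains its minimum on $K$. After a rigid motion, this
point is the origin, the tangent space there is $\R^n\times\{0\}$, and
$K\subset\{z\ge0\}$. For all small $s$, the part of $K$ in the box
$\mathcal B\coloneqq\{r,|z|,|t|\le s\}$ is the graph of a map $(u,w)$ over
$\{r\le s\}$, with $|u|,|w|\le s/2$.

\medskip
\noindent\emph{Step 1. Flattening the vertical component.}
Let $\mu_0\coloneqq\mu(\II)$ at the origin, where $\II=(D^2u(0),D^2w(0))$.
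Since $D^2u(0)$ is positive semidefinite,
\[
  |D^2u(0)|\le\Delta u(0)\le|H|<\theta\mu_0.
\]
Hence $\mu(D^2w(0))\ge\frac34\mu_0$. For $0\le\tau\le1$, the form
$B_\tau\coloneqq(\tau D^2u(0),D^2w(0))$ therefore satisfies
\[
  \mu(B_\tau)\ge\tfrac34\mu_0,\qquad|\tr B_\tau|<\theta\mu_0.
\]
Let $\phi$ be a logarithmic cutoff~\eqref{eq:log-cutoff}. We have $u=O(r^2)$ and
$Du=O(r)$, so on $\{r\le s\}$ the Hessian of $(\phi u,w)$ equals
$B_{\phi(x)}+O(s+\beta)$, and its gradient is $O(s)$. For small $s$ and $\beta$,
Lemma~\ref{lem:perturb}(i) shows that the graph of $(\phi u,w)$ is
$2\theta$-minimal.

We replace $u$ by $\phi u$. The new submanifold, which we still call $K$, is
$2\theta$-minimal and lies in $\{z\ge0\}$. Choose $0<s'<s$ such that $u=0$ on
$\{r\le s'\}$, and such that $D^2w$ is $2\theta$-minimal there, with
$\mu(D^2w)\ge\mu_0/2$. We will decrease $s'$ once more below, independently
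of~$a$.

\medskip
\noindent\emph{Step 2. Inserting the neck.}
Set $b\coloneqq a^{1-\frac1{2n}}$. As $a\to0$, we have
\begin{equation}\label{eq:b}
  b\to0,\qquad\frac ab\to0,\qquad\frac{b^n}\eps=a^{1/2}\to0.
\end{equation}
Replace the graph over $\{r\le s'\}$ by the graph over $\{a\le r\le s'\}$ of
\[
  f\coloneqq\Bigl(-\chi\bigl(\tfrac r{s'}\bigr)c_a,\
  \bigl(1-\chi(\tfrac rb)\bigr)w\Bigr).
\]
By~\eqref{eq:catenoid} and~\eqref{eq:b}, there are numbers $\gamma_a\to0$ such
that
\begin{equation}\label{eq:neck-error}
  |Dc_a|\le\gamma_a,\qquad
  |D^2c_a-\eps D^2\Gamma|\le\gamma_a\eps r^{-n}
  \qquad(r\ge b/2).
\end{equation}
We check that the new submanifold is $4\theta$-minimal for small $a$, in four
regions.

For $a\le r\le b/2$, it is a piece of the catenoid, so $H=0$ and $\mu(\II)>0$.

For $b/2\le r\le b$, the second component of $f$ has bounded Hessian, because
$w=O(r^2)$ and $Dw=O(r)$. By~\eqref{eq:b} and~\eqref{eq:neck-error}, the form
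$\eps^{-1}r^nD^2f$ differs from $(-r^nD^2\Gamma,0)$ by an error that tends to zero
uniformly. The latter form is bounded and trace-free, and has $\mu=1$. Also
$Df\to0$ uniformly, so Lemma~\ref{lem:perturb}(i) gives the claim.

For $b\le r\le s'/2$, we have $D^2f=(-D^2c_a,D^2w)$. For small $a$,
\[
  \mu(D^2f)\ge\max\bigl\{\tfrac12\eps r^{-n},\ \mu(D^2w)\bigr\},\qquad
  |\tr D^2f|\le\sqrt n\,\gamma_a\eps r^{-n}+|\Delta w|<3\theta\mu(D^2f).
\]
The first inequality also gives $|D^2f|\le C\mu(D^2f)$, and we have
$|Df|\le\gamma_a+Cs'$. In both bounds $C$ is independent of $a$ and $s'$.
By Lemma~\ref{lem:perturb}(i),
\[
  |\II-D^2f|\le C(\gamma_a+s')\mu(D^2f).
\]
Thus the claim holds if we fix $s'$ small and then take $a$ small.

On the rest of the submanifold, the modification tends to zero in $C^2$ as
$a\to0$. Since $K$ is compact and $2\theta$-minimal, the claim holds there too.

For small $a$, the graph of $f$ stays in $\mathcal B$, so the new submanifold is
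embedded. By Lemma~\ref{lem:catenoid}, it satisfies $z\ge-\ell_a$, with equality
exactly on its boundary. Translating it by $2\ell_a$ in the $z$-direction
gives~$K_a$.
\end{proof}

We can now attach a cap to each waist of the sheet.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
It suffices to construct an $8\theta$-minimal submanifold for each
$0<\theta<\frac1{16}$. Let $r_1$ be the constant in
Proposition~\ref{prop:section}. By Theorem~\ref{thm:A}, choose a
$\theta$-minimal submanifold $K\subset\R^{n+2}$ diffeomorphic to
$\#_{k_0}(S^1\times S^{n-1})$. Fix $a$ small enough for both
Lemma~\ref{lem:sheet} and Lemma~\ref{lem:cap}. None of these choices depends
on~$R$.

Give $X$ the metric $R^2h$, and form the sheet $\Sigma_a$ over $N$. In the Fermi
chart at each $p\in P$, set
\[
  K_p\coloneqq\{(x,\pm z,t,0,\ldots,0):(x,z,t)\in K_a\}\subset\R^n\times\R^q,
\]
with the sign of the pole $p$. Define
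\[
  M\coloneqq\Sigma_a\cup\bigcup_{p\in P}K_p.
\]
The caps lie over disjoint balls of $N$. Away from the waists, the normal
coordinate has length less than $\ell_a$ on $\Sigma_a$ and greater than $\ell_a$
on the caps. Near each waist, the sheet and the cap form a full catenoid in the
Fermi chart. Hence $M$ is a smooth closed submanifold. It is the connected sum of
$N$ with $\#P$ copies of $K$, so it has the required diffeomorphism type with
$k=k_0\,\#P$.

The cap $K_a$ is compact and does not depend on $R$. Together with
Lemma~\ref{lem:sheet}(ii), this gives a constant $c>0$, independent of $R$, with
the following property. At every point of $M$, in a suitable Fermi chart, the
Euclidean second fundamental form is $4\theta$-minimal, with $\mu(\II)\ge c$ and
$|\II|\le c^{-1}$. For large $R$, Lemma~\ref{lem:perturb}(ii) shows that $M$ is
$8\theta$-minimal for $R^2h$, with $\mu(\II)\ge c/2$. The sectional curvature of
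$R^2h$ is $O(R^{-2})$ on a fixed compact neighborhood of $N$. Since
$8\theta<\frac12$, Lemma~\ref{lem:gauss} gives
\[
  \Ric_M\le O(R^{-2})-\frac{c^2}8\le-\frac{c^2}{16}
\]
for large $R$. For the original metric $h$, the submanifold $M$ is still
$8\theta$-minimal, and $\Ric_M\le-c^2R^2/16$. This proves~(i) for large $R$.

Define $\pi$ to be the normal projection on the part of $\Sigma_a$ outside the
balls $B_p(r_1)$, and let $\pi(K_p)\coloneqq p$. On the part of $\Sigma_a$ over the
annulus $a\le r\le r_1$, compose the normal projection with the radial map
\[
  x\longmapsto\frac{r_1(r-a)}{r_1-a}\,\frac xr.
\]
Then $\pi$ is continuous and is a homeomorphism over $N\setminus P$. It moves
points by at most $3$ in the metric $R^2h$, hence by at most $3/R$ in the metric
$h$. This proves~(ii) for large $R$.
\end{proof}

\section{Representatives of homology classes}\label{sec:homology}

The handles in Theorem~\ref{thm:B} are too small to change a homology class, so
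the last theorem follows from Thom's.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
By Theorem~\ref{thm:thom}, the given class, or a nonzero multiple of it when
$q>2$, is represented by a closed oriented submanifold $N$. If $N$ is empty, we
replace it by a small sphere. Since $X$ is connected and $q\ge2$, we can join the
components of $N$ by thin tubes along disjoint arcs, compatibly with their
orientations. This does not change the class, so we may assume that $N$ is
connected.

Apply Theorem~\ref{thm:B} with $\delta$ less than the injectivity radius of $X$.
The resulting submanifold $M$ is connected and orientable, and we orient it so
that $\pi$ has degree one. Moving each $x\in M$ along the minimizing geodesic to
$\pi(x)$ gives a homotopy from the inclusion of $M$ to $\pi$. Therefore
$[M]=[N]$ in $H_n(X;\Z)$.
\end{proof}

\end{document}
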